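\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H^d}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\XX}{\mathfrak X}
\newcommand{\Bl}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}
\title{Scaling limit of critical Voronoi percolation clusters in hyperbolic space,\\ the associated random walks, and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Poisson--Voronoi percolation in hyperbolic space of any dimension $d\ge2$ and at any intensity, we prove that a large critical cluster converges to the Brownian continuum random tree, and that its random walk converges to Brownian motion on that tree. We also show that the critical exponents $\beta,\gamma,\delta$ take their mean-field values and that $p_c<p_u$. The proof finds an exact Galton--Watson structure inside the cluster. It uses neither exact solvability nor the van den Berg--Kesten inequality.\\
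\textbf{AMS 2020 MSC:} 60K35 (primary), 60D05, 60J80, 60K37, 82B43.\\
\textbf{Keywords and phrases:} Voronoi percolation, hyperbolic space, continuum random tree, non-uniqueness, random walk in random environment.
\end{abstract}

\section{Introduction}

This paper concerns the critical clusters of hyperbolic Poisson--Voronoi percolation, a model introduced by Benjamini and Schramm \cite{BS}. Fix $d\ge2$ and $\lambda>0$, and take a Poisson process of intensity $\lambda$ in $\HH$. Its points are called \emph{nuclei}, and two nuclei are adjacent in the \emph{Delaunay graph} if their Voronoi cells meet. When $d=2$, this graph is a random triangulation of the hyperbolic plane. Colour each nucleus and its cell black with probability $p$ and white otherwise, independently. A \emph{cluster} is a connected component of the graph spanned by the black nuclei.

Write $x\leftrightarrow y$ if $x,y\in\HH$ lie in the same component of the union of the black cells, and let $\theta(p)$ be the probability that a fixed point $o$ lies in an unbounded component. The critical value $p_c=\inf\{p:\theta(p)>0\}$ belongs to $(0,1)$. Let $p_u$ be the infimum of those $p$ for which there is almost surely exactly one unbounded component. The typical cluster is obtained by adding a black nucleus at $o$. We write $\Pb^0_p$ for the resulting law and $K$ for the cluster of $o$.

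\begin{theorem}\label{thm:main}
Let $d\ge2$, $\lambda>0$ and $p=p_c$. Then $K$ is almost surely finite, and there are $\kappa_1,\kappa_2\in(0,\infty)$, depending only on $d$ and $\lambda$, with the following properties. First,
\[\Pb^0_{p_c}(|K|\ge n)\sim\kappa_1n^{-1/2}.\]
Second, let $K_n$ be $K$ conditioned on $|K|\ge n$, with graph metric $d_n$ and counting measure $\nu_n$. Then
\[\Big(K_n,\frac{d_n}{\kappa_2\sqrt n},\frac{\nu_n}{n},o\Big)\overset{(d)}{\longrightarrow}(\T,d_\T,\nu_\T,\rho_\T)\]
in the pointed Gromov--Hausdorff--Prohorov topology, where $\T$ is the Brownian continuum random tree (CRT) conditioned on having mass at least $1$.
\end{theorem}

The statement is annealed: both the tessellation and the colours are averaged over. We do not prove a quenched version. The second result, also annealed, identifies the limit of the random walk.

\begin{theorem}\label{thm:RW}
Let $X^n$ be simple random walk on $K_n$ started at $o$, and let $X^\T$ be Brownian motion on $\T$ started at $\rho_\T$. There is $\kappa_3\in(0,\infty)$ such that, jointly with the convergence in Theorem \ref{thm:main},
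\[\big(X^n_{\lfloor\kappa_3n^{3/2}t\rfloor}\big)_{t\ge0}\overset{(d)}{\longrightarrow}\big(X^\T_t\big)_{t\ge0}.\]
\end{theorem}

The third result describes the phase transition on both sides of $p_c$.

\begin{theorem}\label{thm:near}
Let $d\ge2$ and $\lambda>0$.
\begin{enumerate}[(i)]
\item There is $\kappa_4\in(0,\infty)$ with $\E^0_p|K|\sim\kappa_4/(p_c-p)$ as $p\uparrow p_c$. Moreover $\theta(p)\asymp p-p_c$ as $p\downarrow p_c$.
\item There are $p_1>p_c$ and $C<\infty$ with $\Pb_{p_1}(x\leftrightarrow y)\le Ce^{-\dist(x,y)/4}$ for all $x,y$. For each $p\in(p_c,p_1]$ there are almost surely infinitely many infinite clusters. In particular, $p_c<p_u$.
\end{enumerate}
\end{theorem}

Our starting point is the work of Archer and Croydon \cite{AC}. They proved the analogues of the two scaling limits for the hyperbolic half-planar triangulations of Angel and Ray, and recorded the expectation that the CRT is universal for critical percolation in hyperbolic random geometry. Their proof rests on the domain Markov property, which turns the exploration of a cluster into an explicit random walk. CRT limits are also known for supercritical causal triangulations \cite{CM} and Galton--Watson trees \cite{AL}, where a branching structure is built into the environment. The Voronoi model has neither feature, and its critical value is unknown.

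The strategy is to produce a branching structure from the geometry. We cut a cluster wherever it passes through a rare local pattern, a \emph{neck}, and otherwise keeps away from the hyperplane orthogonal to that neck. If ``keeps away'' is defined correctly, the pieces form an exact single-type Galton--Watson tree. This tree is finite below $p_c$, so its mean offspring is at most one. A positive proportion of any finite subset of $\HH$ lies near the boundary of its convex hull, and we use this to show that large pieces have many children. Together these facts give the upper bound $Cn^{-1/2}$ for the cluster tail. A general lower bound of the same order then forces the tree to be critical with finite variance. This is just enough for the scaling limit.

For Voronoi percolation, $p_c<p_u$ was proved for $d=2$ in \cite{BS} using planar duality. Li and Liu \cite{LL} proved sharpness of the transition in $\HH$, including the lower bound on $\theta$ in Theorem \ref{thm:near}(i). That bound is the only substantial result about the model that we import. We know of no earlier proof of the scaling limits or the critical exponents, even for $d=2$, nor of $p_c<p_u$ at all intensities for $d\ge3$.

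Much more is known for independent percolation. Hutchcroft \cite{H19} proved non-uniqueness and mean-field behaviour on nonamenable hyperbolic quasi-transitive graphs, and his operator bound has recently been extended to all nonamenable quasi-transitive graphs \cite{OAI}. See \cite{DH} for hyperbolic random connection models. On high-dimensional lattices, the cluster and its random walk are now known to converge \cite{BH,RW}. These results do not cover our model. Its annealed law is not a product measure, and a fixed Delaunay graph has no symmetries and has unbounded degrees. Unimodularity is no substitute, since a nonamenable unimodular random graph can have $p_c=p_u$ \cite{AH}.

Several of our tools have precedents. Decompositions into irreducible pieces are the basis of Ornstein--Zernike theory \cite{CI}. Gluing near the boundary of the convex hull was used in \cite{MW,H19}. The passage from a tree to a decorated tree follows the scheme of \cite{St,AC}, but we have only second moments and so need a different estimate. The proof of non-uniqueness is a weighted finite-size criterion in the spirit of \cite{DT,H20}, with stopping sets in place of disjoint occurrence.

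Section \ref{s:bg} collects background. Section \ref{s:blocks} constructs the branching structure and compares the size of a piece with its number of children. Section \ref{s:dec} treats decorated trees. The three theorems are proved in Sections \ref{s:main}, \ref{s:RW} and \ref{s:near}.

\section{Background}\label{s:bg}

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\lambda$, unless a subscript says otherwise. The ball $B(x,r)$ is closed.

\subsection{Galton--Watson trees and the continuum random tree}

The space $(\T,d_\T,\nu_\T,\rho_\T)$ is the real tree coded by a Brownian excursion under It\^o's measure, conditioned on having duration at least $1$. We use the topologies of \cite[Section 2.8]{AC}, including the extension to c\`adl\`ag paths needed for Theorem \ref{thm:RW}.

Let $T$ be a Galton--Watson tree with offspring mean $1$ and variance $\sigma^2\in(0,\infty)$. Then $\Pb(|T|\ge n)\sim(2/\pi\sigma^2n)^{1/2}$. Given $|T|\ge n$, its depth-first height function, with time divided by $n$ and space by $2\sqrt n/\sigma$, converges together with its duration to the excursion coding $\T$ \cite[Section 1]{LG}.

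By induction, $(1-s)^k\ge1-ks+(k-1)_+s^2$ for $s\in[0,1]$ and integers $k\ge0$. Hence every offspring variable $k$ with $\E k\le1$ satisfies
\begin{equation}\label{e:gf}
\E(1-s)^k\ge1-s+\Pb(k=0)s^2 .
\end{equation}

\subsection{Hyperbolic geometry}

For a unit tangent vector $\xi$ based at $x_\xi$, let $\gamma_\xi$ be the geodesic with initial velocity $\xi$. For $z\in\HH$, let $\gamma_\xi(t_\xi(z))$ be the point of $\gamma_\xi$ nearest to $z$, and let $r_\xi(z)$ be its distance from $z$. The function $t_\xi$ is $1$-Lipschitz and its level sets are hyperplanes. Put $H_\xi=\{t_\xi>0\}$. There is a constant $a\ge1$ such that
\begin{equation}\label{e:G}
t_\xi(y)\le t,\quad t_\xi(z)\ge t+1\quad\Longrightarrow\quad[y,z]\text{ passes within distance }a\text{ of }\gamma_\xi(t).
\end{equation}
Indeed, points of the two hyperplanes at distances $r,r'$ from the axis satisfy $\cosh\dist\ge(\cosh1-1)\cosh r\cosh r'$. They are therefore at least $r+r'-C$ apart, and \eqref{e:G} follows from thinness of triangles.

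For a large constant $L$, define
\[\Omega_\xi=\{z:\dist(z,\{t_\xi\le L\})>L\},\qquad\text{so that}\quad\{t_\xi>2L\}\subset\Omega_\xi\subset\{t_\xi>L\}.\]
The reason for this shape is the following nesting property, which half-spaces do not have.

\begin{lem}\label{l:nest}
The following holds if $L$ is large enough. If $t_{\xi'}(x_\xi)\le1-L$ and $\Omega_\xi$ contains a point within distance $1$ of $\gamma_{\xi'}(-L/2)$, then $\overline{H_{\xi'}}\subset\Omega_\xi$.
\end{lem}
\begin{proof}
Let $v$ be the signed distance to $\{t_\xi=L\}$, so that $\Omega_\xi=\{v>L\}$ and $v(x_\xi)<0$. Take $z$ with $t_{\xi'}(z)\ge0$. By \eqref{e:G}, the segment $[x_\xi,z]$ contains a point $w$ within distance $a$ of $\gamma_{\xi'}(-L/2)$. Thus $v(w)>L-a-1$ and $\dist(w,z)\ge L/2-a$. Along a geodesic, $\sinh v$ solves $f''=f$. It vanishes between $x_\xi$ and $w$, so it has the form $c\sinh(u-u_0)$ in the arclength $u$. Consequently $\sinh v(z)\ge e^{L/2-a}\sinh(L-a-1)>\sinh L$.
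\end{proof}

Fix such an $L\ge10(a+3)$. Necks will be allowed only at a sparse periodic set of positions. The automorphisms of the form $-\sqrt2x_0^2+x_1^2+\dots+x_d^2$ over $\mathbb Z[\sqrt2]$ give a cocompact lattice of isometries of $\HH$ \cite{Bo}. It contains the reflection $\iota:x_1\mapsto-x_1$. Let $\xi_0$ be a unit normal to the mirror of $\iota$. By residual finiteness and Selberg's lemma, the lattice has a torsion-free normal subgroup $\Gamma$ of finite index whose non-trivial elements move $x_{\xi_0}$ by more than $100L$. Put
\[\XX=\{\pm g\xi_0:g\in\Gamma\}.\]
The group $\Gamma\cup\Gamma\iota$ acts transitively on $\XX$. The $\Gamma$-translates of a Dirichlet domain $\Phi$ are called \emph{tiles}. Let $V(A)$ be the number of tiles meeting a set $A$.

\begin{lem}\label{l:hull}
There are $c>0$ and $R\ge7L$ such that, for each finite $A\subset\HH$, at least $cV(A)$ vectors $\xi\in\XX$ satisfy $A\subset\{t_\xi<-7L\}$ and $\dist(x_\xi,A)\le R$.
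\end{lem}
\begin{proof}
Benjamini and Eldan \cite{BE} proved that the convex hull $\mathcal C$ of the $1$-neighbourhood $A_1$ of $A$ has volume at most $C\vol A_1$. So $\vol\mathcal C\le CV(A)$. By the linear isoperimetric inequality, the points of $\mathcal C$ at distance more than $r$ from $\partial\mathcal C$ have volume at most $e^{-(d-1)r}\vol\mathcal C$. For a large constant $r$, this set contains at most $V(A)/2$ whole tiles. Hence at least half of the tiles meeting $A$ are within bounded distance of an open half-space $H_\zeta$ disjoint from $A$, and we may take $x_\zeta$ within bounded distance of the tile.

For each $\zeta$ there is $\xi\in\XX$ with $\{t_\xi\ge-7L\}\subset H_\zeta$. To see this, recall that pairs of fixed points of elements of $\Gamma$ are dense in $(\partial\HH)^2$. Choose $g$ whose attracting point is interior to the ideal boundary of $H_\zeta$ and whose repelling point is outside the closure of $\{t_{\xi_0}\ge-7L\}$, and take $\xi=g^n\xi_0$ for large $n$. The same $\xi$ works for all vectors near $\zeta$. By cocompactness, $\dist(x_\xi,x_\zeta)$ can therefore be bounded uniformly. Each $\xi$ arises from boundedly many tiles.
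\end{proof}

\subsection{Flowers}

A closed ball is \emph{empty} if its interior contains no nucleus. Two nuclei are adjacent exactly when they lie on a common empty ball. The \emph{flower} $\Fl(x)$ of a nucleus $x$ is the union of the empty balls through $x$. It is almost surely compact, and it contains the cell and the neighbours of $x$. We use three facts.
\begin{enumerate}[(F1)]
\item Changing the configuration outside $\Fl(x)$ changes neither $\Fl(x)$ nor the neighbours of $x$.
\item Adding nuclei creates no edges between old nuclei, and the old cell of $x$ is covered by the new cells of $x$ and of the added nuclei. So adding black nuclei can only enlarge clusters.
\item If no ball of radius $1/2$ inside $B(\gamma_\xi(t),a+1)$ is empty, then no empty ball meets both $\{t_\xi\le t\}$ and $\{t_\xi\ge t+1\}$.
\end{enumerate}
For (F3), such a ball would have radius at least $1/2$ and would meet $B(\gamma_\xi(t),a)$, by \eqref{e:G}. Finally, a union bound over a net gives
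\begin{equation}\label{e:hole}
\Pb\big(\text{an empty ball of radius at least }r\text{ meets }B(x,\rho)\big)\le C_\rho\exp(-ce^{(d-1)r}).
\end{equation}

\subsection{A lower bound for the critical cluster}

The result of Li and Liu \cite{LL} that we need is that, for every $d\ge2$ and $\lambda>0$,
\begin{equation}\label{e:LL}
\theta(p)\ge c(p-p_c)\qquad\text{for }p>p_c.
\end{equation}
We convert it into a bound at $p_c$ by the entropy method, which goes back to Newman \cite{Ne}; see also \cite{DM}.

\begin{lem}\label{l:lower}
Let $a_n=\E^0_{p_c}[|K|\wedge n]$. For $0<\varepsilon\le(1-p_c)/2$,
\begin{equation}\label{e:ent}
\theta(p_c+\varepsilon)\le2\Pb^0_{p_c}(|K|\ge n)+C\varepsilon^2a_n .
\end{equation}
Consequently $a_n\ge c\sqrt n$.
\end{lem}
\begin{proof}
By (F2), $\theta(p)\le\Pb^0_p(|K|\ge n)$. Given the tessellation, explore $K$ one colour at a time until it is exhausted or $n$ of its nuclei have been found. By Wald's identity, the expected number of colours revealed at $p_c$ is at most $a_n/p_c$. So the law of the exploration at $p_c$ has relative entropy at most $C\varepsilon^2a_n$ with respect to its law at $p_c+\varepsilon$. The relative entropy of $P$ with respect to $P'$ is at least $(\sqrt{P(A)}-\sqrt{P'(A)})^2$ for every event $A$, which gives \eqref{e:ent}. With \eqref{e:LL}, we get $c\varepsilon\le2a_n/n+C\varepsilon^2a_n$. Take $\varepsilon$ to be a small multiple of $1/a_n$.
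\end{proof}

\section{Necks, cuts and blocks}\label{s:blocks}

In this section $p\in[p_c/2,p_c]$ and $\theta(p)=0$, so that all clusters are finite. Constants are uniform in such $p$.

\subsection{Necks and cuts}

For $\xi\in\XX$, let $D_\xi=\{|t_\xi|\le3L,\ r_\xi\le a+2\}$. Fix a small $s>0$ with $3L/s$ an integer, and then a much smaller $s'>0$. Let $E_\xi$ be the following event, which concerns only the nuclei in $D_\xi\cap H_\xi$.
\begin{itemize}
\item For each $1\le j\le3L/s$, the ball $B(\gamma_\xi((j-\frac12)s),s')$ contains exactly one nucleus, and it is black.
\item All other nuclei are white and satisfy $r_\xi>2s$.
\item No ball of radius $s$ inside $D_\xi\cap H_\xi\cap\{r_\xi>2s\}$ is empty.
\end{itemize}
We also give each pair $\pm\xi$ an independent fair \emph{switch}, regarded as part of the configuration $\omega$ and located at $x_\xi$. Call $\xi$ a \emph{neck} if $E_\xi\cap E_{-\xi}$ holds and its switch is on. The black nuclei of $D_\xi$ then form its \emph{path}.

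For small $s$, no ball of radius $1/4$ inside the cylinder of a neck is empty. This has two consequences.
\begin{enumerate}[(N1)]
\item A nucleus with $\pm t_\xi\ge1$ has its flower in $H_{\pm\xi}$. This follows from (F3).
\item Consecutive path nuclei are adjacent, and those with $|t_\xi|\le3L-1$ have no other black neighbours.
\end{enumerate}
For (N2), the ball whose diameter joins two consecutive path nuclei is empty. An empty ball through a path nucleus with $|t_\xi|\le3L-1$ has radius less than $1/4$ and lies in $D_\xi$. If it passed through two non-consecutive path nuclei, then for small $s'$ strict convexity would put an intermediate one in its interior.

The edge of the path crossing $\{t_\xi=0\}$ is its \emph{central edge}. A neck $\xi$ is a \emph{cut} if the cluster containing its path is finite and all nuclei of that cluster off the path lie in $\Omega_\xi\cup\Omega_{-\xi}$. By (N1) and (N2), the central edge of a cut is a bridge. It separates the cluster into two graphs $K_\xi\subset H_\xi$ and $K_{-\xi}\subset H_{-\xi}$.

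Suppose that $\xi$ is a neck. Explore the black nuclei from the front end of the central edge without using that edge, and stop if a nucleus is found that is neither on the path nor in $\Omega_\xi$. By (F1), (N1) and (N2), this exploration depends only on $\omega|_{H_\xi}$. Let $G_\xi\subset E_\xi$ be the set of configurations in $H_\xi$ for which it exhausts a finite component without being stopped. Then
\begin{equation}\label{e:prod}
\{\xi\text{ is a cut}\}=G_\xi\cap G_{-\xi}\cap\{\text{the switch of }\xi\text{ is on}\},
\end{equation}
and on this event the graph $K_\xi$ is a function of $\omega|_{H_\xi}$.

The components left after deleting the central edges of all cuts are the \emph{blocks}. Two nuclei of a cluster lie in different blocks exactly when the hyperplane $\{t_\xi=0\}$ of one of its cuts separates them.

\begin{lem}\label{l:her}
\begin{enumerate}[(i)]
\item Let $\xi'$ be a cut, and let $\xi\ne\pm\xi'$ be a neck whose path lies in $K_{-\xi'}$. Then $D_\xi\subset H_{-\xi'}$. Moreover, $\xi$ is a cut if and only if all nuclei of $K_{-\xi'}$ off its path lie in $\Omega_\xi\cup\Omega_{-\xi}$. In that case $\overline{H_{\xi'}}$ is contained in $\Omega_\xi$ or in $\Omega_{-\xi}$.
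\item Let $\mathcal K\subset\mathcal K'$ be clusters in two configurations, in both of which $\xi$ is a neck. If $\xi$ is a cut of $\mathcal K'$ and separates two nuclei of $\mathcal K$, then it is a cut of $\mathcal K$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The path of $\xi$ lies in $\Omega_{-\xi'}$. This gives $D_\xi\subset H_{-\xi'}$ and $t_{\xi'}(x_\xi)\le1-L$. The stated condition is clearly necessary. If it holds, it applies to a path nucleus of $\xi'$ within distance $1$ of $\gamma_{\xi'}(-L/2)$. Lemma \ref{l:nest} then puts $\overline{H_{\xi'}}$, and so $K_{\xi'}$, inside $\Omega_\xi$ or $\Omega_{-\xi}$.

(ii) The nuclei of $\mathcal K$ off the path lie in $\Omega_\xi\cup\Omega_{-\xi}$. Since $\mathcal K$ is connected and meets both sides, (N1) and (N2) show that it contains the path.
\end{proof}

\subsection{The branching structure}

For a block $\Bl$, let $N$ be its number of nuclei and $\Delta$ the number of cuts whose central edge is incident to it. Then $\Delta\le N$.

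Let $q$ be the probability that $\xi_0$ is a cut, and let $\Qb$ be the law conditioned on this event. Under $\Qb$, the \emph{first block} is the block of $K_{\xi_0}$ containing the front end of the central edge, and that nucleus is its \emph{entry}. The endpoints in it of its other $k=\Delta-1$ cuts are its \emph{exits}. With probability bounded below, $\xi_0$ is a neck whose path is an entire cluster. Hence
\begin{equation}\label{e:nondeg}
q\ge c,\qquad\Qb(k=0)\ge c .
\end{equation}
When using blocks under $\Pb^0$, we place the added nucleus $o$ uniformly in $\Phi$. This does not change the law of $K$ up to isometry. The block containing $o$ is the \emph{root block}.

\begin{prop}\label{p:GW}
Under $\Qb$, given the first block, the graphs beyond its $k$ exits, with their decompositions into blocks, are independent copies of $K_{\xi_0}$. The same holds under $\Pb^0$ for the graphs beyond the $\Delta$ cuts of the root block. In particular, the blocks of $K_{\xi_0}$ form a Galton--Watson tree with independent, identically distributed decorations, and $\E_\Qb k\le1$.
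\end{prop}
\begin{proof}
Consider the event that the cuts in question, oriented away from the block, are exactly $\xi_1,\dots,\xi_j$. There are countably many such events. If this one is non-empty, the half-spaces $H_{\xi_i}$ are disjoint by Lemma \ref{l:her}(i).

Take a configuration in the event and replace $\omega|_{H_{\xi_i}}$ by any other element of $G_{\xi_i}$. By \eqref{e:prod}, $\xi_i$ remains a cut and the graph $K_{-\xi_i}$ is unchanged. By Lemma \ref{l:her}(i), so are the necks and cuts within $K_{-\xi_i}$. Thus the event and the block are preserved. Repeating this for each $i$ shows that the event has the form $A\cap G_{\xi_1}\cap\dots\cap G_{\xi_j}$, where $A$ and the block depend only on $\omega$ outside $\bigcup_iH_{\xi_i}$.

Conditionally on the event and the block, the restrictions $\omega|_{H_{\xi_i}}$ are therefore independent, with laws $\Pb(\,\cdot\mid G_{\xi_i})$. Each determines $K_{\xi_i}$ and, by Lemma \ref{l:her}(i) applied to $-\xi_i$, its cuts. Transitivity on $\XX$ identifies their laws. The resulting Galton--Watson tree is almost surely finite, so $\E_\Qb k\le1$.
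\end{proof}

For a $\Gamma$-invariant function $F\ge0$ of a block and the configuration, define
\[\langle F\rangle=\E\sum_{x\in\Phi\text{ a black nucleus}}\frac{F(\Bl_x)}{N(\Bl_x)},\]
where $\Bl_x$ is the block of $x$. The Mecke formula and the mass transport principle for $\Gamma$ give, for functions $F$ of $(N,\Delta)$,
\begin{equation}\label{e:mtp}
\langle NF\rangle=\lambda p\vol(\Phi)\,\E^0[F(\text{root block})],\qquad\langle\Delta F\rangle=2q\,\E_\Qb[F(\text{first block})].
\end{equation}
The first identity holds for general $F$. The factor $2$ counts the $\Gamma$-orbits in $\XX$.

\subsection{Large blocks have many cuts}

\begin{prop}\label{p:mom}
For $j=2,3$, we have $\langle N^j\rangle\le C(1+\langle\Delta^j\rangle)$.
\end{prop}
\begin{proof}
Let $f(N)=(N\wedge n_0)^{j-1}$ and write $[F]=\langle Ff(N)\rangle$. Note that $[N]<\infty$. We prove
\begin{equation}\label{e:goal}
[N]\le C[\Delta]+C
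\end{equation}
uniformly in $n_0$. H\"older's inequality then gives $\langle(N\wedge n_0)^j\rangle\le C\langle\Delta^j\rangle^{1/j}\langle(N\wedge n_0)^j\rangle^{1-1/j}+C$, and the proposition follows on letting $n_0\to\infty$.

\medskip\noindent\textbf{Step 1: large empty balls are rare near a block.}
Let $\eta^*$ be the set of black nuclei outside $\mathcal D=\bigcup_\xi D_\xi$. Let $\varrho(x)$ be the supremum of the radii of balls that meet $B(x,2R+2)$ and have no point of $\eta^*\setminus\{x\}$ in their interior. We have $D_\xi\subset B(x_\xi,4L)$, and distinct base points are $100L$ apart. So a ball of large radius $r$ has volume at least $ce^{(d-1)r}$ outside $\mathcal D$. As in \eqref{e:hole}, $\Pb(\varrho(x)\ge r)\le C\exp(-ce^{(d-1)r})$.

Adding a point to $\eta^*$ changes no necks. By (F2) and Lemma \ref{l:her}(ii), it can only enlarge the root block. It can only decrease $\varrho(o)$. Apply the Harris inequality for Poisson processes \cite[Chapter 20]{LP} to $\eta^*$, conditionally on everything else. With mass transport, this gives, for non-decreasing $g\ge0$,
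\begin{equation}\label{e:fkg}
\Big[\sum_{x\in\Bl}g(\varrho(x))\Big]\le[N]\sup_x\E g(\varrho(x)).
\end{equation}
Let $V=V(\Bl)$, and let $U$ be the number of tiles meeting the flowers of the nuclei of $\Bl$. Since $\Fl(x)\subset B(x,2\varrho(x))$, we obtain from \eqref{e:fkg} that
\begin{equation}\label{e:U}
[U]\le C[N],\qquad[U]\le C_r[V]+\delta_r[N],\qquad\text{where }\delta_r\to0\text{ as }r\to\infty.
\end{equation}
For the second bound, treat separately the nuclei with $\varrho\le r$ and those with $\varrho>r$.

\medskip\noindent\textbf{Step 2: crowding is rare near a block.}
The $U$ tiles above form a connected set. Let $Z_\rho$ count the nuclei within distance $\rho$ of them, so that $N\le Z_\rho$. There are at most $C^u$ connected sets of $u$ tiles containing $\Phi$. For each, the number of nuclei other than $o$ within distance $\rho$ is Poisson with mean at most $C_\rho u$. By a Chernoff bound and a union bound, there is a constant $M_\rho$ such that, under $\Pb^0$, we have $Z_\rho\le M_\rho U+Y$ for a variable $Y\ge0$ with an exponential tail.

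Thus either $Z_\rho\le2M_\rho U$ or $N\le Z_\rho\le2Y$. By \eqref{e:mtp}, the second case contributes at most $C\E^0Y^3$ to $[Z_\rho]$. So $[Z_\rho]\le C_\rho([U]+1)$. Combining this with \eqref{e:U}, and taking $\rho=0$ and $r$ large for the second inequality, gives
\begin{equation}\label{e:Z}
[Z_\rho]\le C_\rho([N]+1),\qquad[N]\le C[V]+C .
\end{equation}

\medskip\noindent\textbf{Step 3: there are many places to attach a cut.}
Call $\xi\in\XX$ a \emph{site} of $\Bl$ if some $y\in\Bl$ is within distance $R$ of $x_\xi$ and the whole cluster containing $\Bl$ lies in $\{t_\xi\le-6L\}$. We claim that there are at least $cV-C\Delta$ sites.

Take one of the vectors $\xi$ given by Lemma \ref{l:hull} for $A=\Bl$, and $y\in\Bl$ within distance $R$ of $x_\xi$. Put $\zeta=-\gamma_\xi'(-5L)$. Then $\Bl\subset\Omega_\zeta\subset\{t_\xi<-6L\}$. Let $\xi'$ be a cut of $\Bl$, oriented outwards. If $t_{\xi'}(x_\zeta)\le1-L$, then Lemma \ref{l:nest} gives $K_{\xi'}\subset\Omega_\zeta$. Suppose instead that $t_{\xi'}(x_\zeta)>1-L$. Either $y$ is on the path of $\xi'$, or $t_{\xi'}(y)<-L$ and \eqref{e:G} applies to $[y,x_\zeta]$. In both cases $\dist(x_\xi,x_{\xi'})\le C$. So each cut excludes boundedly many $\xi$, which proves the claim.

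Put $\rho=R+2+2r$. Call a site \emph{tame} if
\begin{enumerate}[(T1)]
\item every ball of radius $r$ meeting $B(x_\xi,R+2)$ has a point of $\eta^*$ in its interior;
\item the ball $B_*=B(x_\xi,\rho)$ contains at most $M$ nuclei.
\end{enumerate}
At most $C\sum_{x\in\Bl}\one\{\varrho(x)\ge r\}$ sites violate (T1), and at most $C_\rho Z_{\rho+R}/M$ violate (T2). Choose $r$ and then $M$ large. By \eqref{e:fkg} and \eqref{e:Z}, the number $W$ of tame sites satisfies
\begin{equation}\label{e:W}
[N]\le C[W]+C[\Delta]+C .
\end{equation}

\medskip\noindent\textbf{Step 4: attaching a cut.}
We show that, for each $\xi\in\XX$ and $n\ge1$,
\begin{equation}\label{e:surg}
\Pb(\xi\text{ is a tame site of a block with }N\ge n)\le C\,\Pb(\xi\text{ is a cut and the block behind it has }N\ge n).
\end{equation}
A given $\xi$ is a tame site of at most $M$ blocks, and $f$ is a positive combination of the functions $\one\{N\ge n\}$. So \eqref{e:surg} and mass transport give $[W]\le C[\Delta]$, and \eqref{e:goal} follows from \eqref{e:W}.

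Obtain $\omega'$ from $\omega$ as follows. Inside $B_*$, delete each nucleus with probability $1/2$, add an independent Poisson process of intensity $\lambda/2$, and resample all colours. Also resample the switches whose cylinders meet $B_*$. Then $\omega'$ has the same law as $\omega$.

Suppose that $\omega$ belongs to the event on the left of \eqref{e:surg}, with block $\Bl$, cluster $\mathcal K$ and nucleus $y\in\Bl\cap B(x_\xi,R)$. Drop the subscript $\xi$ from $t$ and $\gamma$. Let $\Theta$ be the set of points with $t<-3L$ that are within distance $s/2$ of
\[[y,\gamma(-4L)]\ \cup\ B(\gamma(-4L),a+1)\ \cup\ [\gamma(-4L),\gamma(-3L)].\]
Consider the following requirements.
\begin{itemize}
\item The deleted nuclei are exactly those in $D_\xi$, and the nuclei added in $D_\xi$ realise $E_\xi\cap E_{-\xi}$.
\item The other added nuclei form a black set $\Sigma\subset\Theta$, and every point of $\Theta$ is within distance $s$ of $\Sigma$.
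\item A retained nucleus of $B_*$ is black exactly when it is in $\mathcal K$ or within distance $1$ of $\Theta$.
\item The switch of $\xi$ is on, and the other resampled switches are off.
\end{itemize}
There are at most $M$ old nuclei in $B_*$. The new ones can be supplied by placing one in each of boundedly many small balls of fixed radius. So the requirements have conditional probability at least $c$. We check that they put $\omega'$ in the event on the right of \eqref{e:surg}. Let $\mathcal K'$ be the cluster of $y$ in $\omega'$.

No white nucleus is within distance $s$ of $\Theta$, or of the short segment joining $\gamma(-3L)$ to the end of the path. Both sets are therefore black. So $y$, $\Sigma$ and the path are connected through black nuclei of $B_*$.

Next consider the configuration $\omega+\Sigma$. By (F3), the flowers of nuclei of $\mathcal K$ in it avoid $D_\xi$. By (F1), these nuclei have the same neighbours in $\omega'$ as in $\omega+\Sigma$. By (F2), each is joined to $\Sigma\cup\{y\}$ in $\omega+\Sigma$ by edges having an endpoint in $\mathcal K$. Hence $\mathcal K\subset\mathcal K'$.

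Let $A$ consist of $\mathcal K$ and the black nuclei of $\omega'$ in $B_*$. The nuclei of $A\setminus\mathcal K$ lie in $B(x_\xi,R+2)$, so by (T1) their neighbours lie in $B_*$. A neighbour of a nucleus of $\mathcal K$ is either in $\Sigma$ or is an old neighbour. So every black neighbour of $A$ is in $A$, and $\mathcal K'\subset A$. The nuclei of $A$ off the path have $t\le-3L+1$, and so lie in $\Omega_{-\xi}$. Thus $\xi$ is a cut.

Finally, any other cut of $\mathcal K'$ has its cylinder disjoint from $B_*$, so it was a neck in $\omega$. By Lemma \ref{l:her}(ii) it does not separate two nuclei of $\Bl$. It does not separate $y$ from the path of $\xi$ either, since these are connected within $B_*$. So the block behind $\xi$ contains $\Bl$.
\end{proof}

\section{Scaling limit of decorated critical trees}\label{s:dec}

Let $\Bl$ be a random finite connected graph with $N$ vertices, an entry and $k\le N$ exits. Build a graph $\mathcal G$ by joining each exit by an edge to the entry of an independent copy of $\Bl$, and continuing recursively. Build $\mathcal G_0$ in the same way, but starting from a rooted connected graph with $N_0$ vertices and $k_0\le N_0$ exits, whose law may be different. Write $d_{\rm gr}$ for the graph metric, $R_{\rm eff}$ for effective resistance, $\nu$ for counting measure and $\tilde\nu$ for the degree measure.

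\begin{prop}\label{p:dec}
Suppose that $\E k=1$, $\Pb(k=0)>0$, $\E N^2<\infty$, $\E N_0<\infty$ and $\E k_0>0$. There are $\kappa_1,\kappa_2,\kappa',\kappa''\in(0,\infty)$ such that $\Pb(|\mathcal G_0|\ge n)\sim\kappa_1n^{-1/2}$ and the following hold conditionally on $|\mathcal G_0|\ge n$.
\begin{enumerate}[(i)]
\item The rooted space $(\mathcal G_0,d_{\rm gr}/\kappa_2\sqrt n,\nu/n)$ converges in distribution to $\T$.
\item The uniform distance between $d_{\rm gr}/\kappa_2\sqrt n$ and $R_{\rm eff}/\kappa'\sqrt n$ tends to $0$ in probability. So does the Prohorov distance between $\nu/n$ and $\tilde\nu/\kappa''n$ in the rescaled space.
\end{enumerate}
\end{prop}
\begin{proof}
Let $T$ be the tree of blocks of $\mathcal G$. Put $\mu=\E N$ and $\sigma^2=\mathrm{Var}(k)\in(0,\infty)$.

\medskip\noindent\textbf{Step 1: measures and conditioning.}
Take an infinite sequence of independent copies of $\mathcal G$ and list their blocks in depth-first order. The blocks in this list are independent and identically distributed. The first tree with at least $n/\mu$ blocks ends at an index whose ratio to $n$ is tight. By the law of large numbers, the partial sums of the block sizes up to that index are uniformly within $o(n)$ of the linear function of slope $\mu$, in probability. The same holds for the total degrees of the blocks, with a slope that we call $\kappa''\mu$, since they are at most $N^2+N+1$.

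By the tail asymptotics of $|T|$, the probability that some tree up to this one has between $(1-\delta)n/\mu$ and $(1+\delta)n/\mu$ blocks is $O(\delta)+o(1)$. So, with probability tending to one, this tree is also the first with at least $n$ vertices. Equivalently, the symmetric difference of $\{|T|\ge n/\mu\}$ and $\{|\mathcal G|\ge n\}$ has probability $o(n^{-1/2})$. The two conditionings can therefore be interchanged, and
\begin{equation}\label{e:tail}
\Pb(|\mathcal G|\ge n)\sim(2\mu/\pi\sigma^2n)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: large blocks do not affect distances.}
Give each block the weight $Y=N\one\{N>M\}$, and let $S$ be the largest total weight of a line of descent. Let $\varepsilon=\varepsilon_M\ge0$ be the largest solution of
\[\Pb(k=0)\,\varepsilon^2=(4+2\varepsilon)\,\E Y^2 .\]
Then $\varepsilon_M\to0$ as $M\to\infty$. We claim that
\begin{equation}\label{e:max}
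\Pb(S>x)\le\varepsilon/x\qquad\text{for all }x>0 .
\end{equation}
Let $u_h(x)$ be the same probability when only the first $h$ generations are counted, so that $u_0=0$. Assume the bound for $u_h$ and take $x>\varepsilon$. When $Y\le x/2$ we have $u_h(x-Y)\le\varepsilon/x+2\varepsilon Y/x^2$. The map $s\mapsto1-(1-s)^k$ is increasing and $k$-Lipschitz on $[0,1]$, and $kY\le Y^2$. Using \eqref{e:gf},
\begin{align*}
u_{h+1}(x)&\le\Pb(Y>x/2)+\E\big[1-(1-\varepsilon/x)^k\big]+\frac{2\varepsilon\,\E[kY]}{x^2}\\
&\le\frac\varepsilon x+\frac{(4+2\varepsilon)\E Y^2-\Pb(k=0)\varepsilon^2}{x^2}=\frac\varepsilon x .
\end{align*}
This proves \eqref{e:max}. Hence $\Pb(S>\delta\sqrt n\mid|T|\ge n/\mu)\le C\varepsilon_M/\delta$, with $C$ depending on the law of $\Bl$. In particular, the largest block has $o(\sqrt n)$ vertices in conditional probability.

\medskip\noindent\textbf{Step 3: distances.}
Work with either $d_{\rm gr}$ or $R_{\rm eff}$. Both are additive across bridges. Let $w_i\in[1,N]$ be the distance from the entry of a block to the entry of its $i$th child, and put
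\[\chi=\E\sum_{i\le k}w_i\in[1,\infty),\qquad\chi_M=\E\Big[\one\{N\le M\}\sum_{i\le k}w_i\Big].\]
For $v\in T$ in generation $|v|$, let $\ell(v)$ be the sum of the $w$'s along its ancestral line. Let $\ell_M(v)$ be the part of this sum coming from blocks with $N\le M$. By the many-to-one formula and Hoeffding's inequality,
\[\E\#\{v:|v|=h,\ |\ell_M(v)-\chi_Mh|>\delta\sqrt n\}\le2\exp\big(-2\delta^2n/hM^2\big).\]
For any fixed $A$, the sum of these bounds over $h\le A\sqrt n$ is $o(n^{-1/2})$. The conditioned height divided by $\sqrt n$ is tight, $0\le\ell-\ell_M\le S$, and $\chi_M\to\chi$. Letting $n\to\infty$ and then $M\to\infty$ gives
\[n^{-1/2}\max_{v\in T}\big|\ell(v)-\chi|v|\big|\to0\quad\text{in conditional probability}.\]
The distance between a vertex of block $u$ and a vertex of block $v$ is $\ell(u)+\ell(v)-2\ell(u\wedge v)$, up to a constant times the largest block size. It is therefore uniformly within $o(\sqrt n)$ of $\chi$ times the distance in $T$.

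Match the $i$th block in depth-first order with the times near $i\mu/n$ of the limiting excursion. The convergence of the height function shows that this correspondence has vanishing distortion. By Step 1, it matches both $\nu/n$ and $\tilde\nu/\kappa''n$ asymptotically with Lebesgue measure. This proves (i) and (ii) for $\mathcal G$. The constants $\kappa_2$ and $\kappa'$ are the values of $2\chi/\sigma\sqrt\mu$ for the two metrics.

\medskip\noindent\textbf{Step 4: the root.}
Let $\psi(h)=1-\E e^{-h|\mathcal G|}$. By \eqref{e:tail}, $\psi(h)$ is asymptotic to a multiple of $\sqrt h$. Dominated convergence gives
\[1-\E e^{-h|\mathcal G_0|}=\E\big[1-e^{-hN_0}(1-\psi(h))^{k_0}\big]\sim\E[k_0]\,\psi(h).\]
So $\Pb(|\mathcal G_0|\ge n)\sim\E[k_0]\,\Pb(|\mathcal G|\ge n)$, by Karamata's Tauberian theorem. The sub-event that exactly one of the $k_0$ attached graphs has at least $n$ vertices has the same asymptotic probability. Given that sub-event, the large graph has the law of $\mathcal G$ conditioned on $|\mathcal G|\ge n$. The remainder converges in total variation to a finite graph, namely a $k_0$-biased root graph with $k_0-1$ copies of $\mathcal G$ attached. It therefore vanishes under rescaling.
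\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

By Propositions \ref{p:GW} and \ref{p:dec} and by \eqref{e:nondeg}, the theorem follows from the next statement. We write $N_0$ and $k_0$ for the size and number of cuts of the root block.

\begin{prop}\label{p:crit}
We have $\theta(p_c)=0$. At $p=p_c$,
\[\E_\Qb k=1,\qquad\E_\Qb N^2<\infty,\qquad\E^0N_0<\infty,\qquad\E^0k_0>0 .\]
\end{prop}
\begin{proof}
Let $p\in[p_c/2,p_c]$ satisfy $\theta(p)=0$. By \eqref{e:mtp} and Proposition \ref{p:GW}, $\langle\Delta^2\rangle=2q\,\E_\Qb[1+k]\le4$. Proposition \ref{p:mom} gives $\langle N^2\rangle\le C$. By \eqref{e:mtp} and \eqref{e:nondeg},
\begin{equation}\label{e:first}
\E_\Qb N\le C,\qquad0<\E^0k_0\le\E^0N_0\le C .
\end{equation}
Put $\psi=\psi(h)=1-\E_\Qb e^{-h|K_{\xi_0}|}$. The branching property gives $1-\psi=\E_\Qb[e^{-hN}(1-\psi)^k]$, and hence
\begin{equation}\label{e:fix}
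\E_\Qb(1-\psi)^k-(1-\psi)\le h\,\E_\Qb N\le Ch .
\end{equation}
By \eqref{e:gf} and \eqref{e:nondeg}, the left side is at least $c\psi^2$. So $\psi\le C\sqrt h$. Also,
\begin{equation}\label{e:root}
1-\E^0e^{-h|K|}\le h\,\E^0N_0+\psi\,\E^0k_0\le C(h+\psi).
\end{equation}
Taking $h=1/n$ gives $\Pb^0_p(|K|\ge n)\le Cn^{-1/2}$ for all $p\in[p_c/2,p_c)$. Given the tessellation, the event $\{|K|\ge n\}$ depends on finitely many colours, so its probability is continuous in $p$. The bound therefore holds at $p_c$, and $\theta(p_c)=0$. Section \ref{s:blocks} and \eqref{e:first}--\eqref{e:root} now apply at $p_c$.

Take $p=p_c$ and $h=1/n$. By Lemma \ref{l:lower}, the left side of \eqref{e:root} is at least $c\sqrt h$. So $\psi\ge c\sqrt h$ for large $n$, and \eqref{e:fix} becomes
\[\frac{1-\E_\Qb k}{\psi}+\E_\Qb\Big[\frac{(1-\psi)^k-1+k\psi}{\psi^2}\Big]\le C .\]
Both terms are non-negative, and $\psi\to0$. Hence $\E_\Qb k=1$ and, by Fatou's lemma, $\E_\Qb[k(k-1)]<\infty$. By \eqref{e:mtp}, $\langle\Delta^3\rangle<\infty$. Proposition \ref{p:mom} gives $\langle N^3\rangle<\infty$, and so $\E_\Qb N^2=\langle\Delta N^2\rangle/2q<\infty$.
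\end{proof}

\section{Random walk scaling limit}\label{s:RW}

We use the following case of a theorem of Croydon \cite[Theorem 1.2]{Cr}. Suppose that finite rooted networks, each with its effective resistance metric and a measure of full support, converge in the pointed Gromov--Hausdorff--Prohorov sense to a compact resistance space whose measure has full support. Then the spaces can be embedded in a common metric space in which the laws of the associated Markov processes, started at the roots, also converge. The process associated with $(\T,d_\T,\nu_\T)$ is Brownian motion on $\T$.

\begin{proof}[Proof of Theorem \ref{thm:RW}]
The deduction follows \cite[Section 6]{AC}. By Propositions \ref{p:dec} and \ref{p:crit}, $(K_n,R_{\rm eff}/\kappa'\sqrt n,\tilde\nu/\kappa''n,o)$ converges in distribution to $\T$. By Skorohod's theorem we may assume that the convergence is almost sure. The process associated with this space is the rate-one continuous-time simple random walk, sped up by $\kappa_3n^{3/2}$ with $\kappa_3=\kappa'\kappa''$. Croydon's theorem gives its convergence to $X^\T$.

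By the law of large numbers for the holding times and the continuity of $X^\T$, the discrete-time walk has the same limit. Proposition \ref{p:dec}(ii) lets us return to the graph metric and counting measure. Averaging over the environments completes the proof.
\end{proof}

\section{Critical exponents and non-uniqueness}\label{s:near}

\begin{proof}[Proof of Theorem \ref{thm:near}(i)]
The lower bound on $\theta$ is \eqref{e:LL}. The upper bound follows from \eqref{e:ent} with $n=\lceil\varepsilon^{-2}\rceil$ and Theorem \ref{thm:main}.

The cluster at $p=(1-\varepsilon)p_c$ is the component of $o$ after deleting each other nucleus of the critical cluster with probability $\varepsilon$. Let $m_\varepsilon$ and $\mu_\varepsilon$ be the $\Qb$-expected numbers of exits and of nuclei of the first block that remain joined to its entry, where the entry must itself survive. Let $m^0_\varepsilon$ be the corresponding number of exits for the root block. Proposition \ref{p:GW} gives
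\[\E^0_p|K|=O(1)+\frac{m^0_\varepsilon\mu_\varepsilon}{1-m_\varepsilon},\qquad m^0_\varepsilon\to\E^0k_0,\qquad\mu_\varepsilon\to\E_\Qb N .\]
The $i$th exit is lost with probability at most $\varepsilon N$. As $\varepsilon\to0$, this probability is asymptotic to $\varepsilon\pi_i$, where $\pi_i\in[1,N]$ counts the nuclei lying on every path from the entry to that exit. Since $\E_\Qb[kN]<\infty$, dominated convergence gives $(1-m_\varepsilon)/\varepsilon\to\E_\Qb\sum_{i\le k}\pi_i\in[1,\infty)$.
\end{proof}

For part (ii) we need an integrability estimate at $p_c$. For $x\in\HH$, let $S_0$ be the union of the empty balls meeting $B(x,1)$. For $\rho\in[1,\infty]$, obtain $S_\rho$ from $S_0$ by adding the flowers of all nuclei that can be reached from a black nucleus of $S_0$ by a black Delaunay path lying in $B(x,\rho)$. For finite $\rho$, the set $S_\rho$ is compact and is determined by the configuration inside it, so it is a stopping set. Put
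\[I_\rho=\int\one\{\dist(y,S_\rho)\le1\}\,e^{-\dist(x,y)/4}\,dy .\]

\begin{lem}\label{l:int}
$\E_{p_c}I_\infty<\infty$.
\end{lem}
\begin{proof}
By Lemma \ref{l:her}(i), the hyperplanes of distinct cuts of a cluster are at least $2L$ apart. So nuclei in blocks of generation $j$ are at distance at least $j-1$ from $o$. Their expected number is $\E^0[k_0]\,\E_\Qb[N]$ for every $j\ge1$. Hence
\begin{equation}\label{e:exp}
\E^0\sum_{y\in K}e^{-\dist(o,y)/8}<\infty .
\end{equation}
The contribution of $S_0$ to $I_\infty$ is integrable by \eqref{e:hole}. Let $\phi(y)$ be the diameter of $\Fl(y)$. A nucleus $u\in S_0$ has $\dist(x,u)\le1+\phi(u)$. Summing over the black nuclei $u\in S_0$ and their clusters, the Mecke formula bounds the remaining contribution by
\[C\,\E^0\sum_{y\in K}e^{C(\phi(o)+\phi(y))-\dist(o,y)/4}.\]
The terms with $C(\phi(o)+\phi(y))\le\dist(o,y)/8$ are controlled by \eqref{e:exp}. For the other terms, extend the sum to all nuclei $y$ and use the Mecke formula again. Adding nuclei only shrinks flowers, so the doubly exponential tail \eqref{e:hole} makes the resulting integral finite.
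\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:near}(ii)]
Let $\beta(z)$ be the largest empty ball centred at $z$. Fix a large ball $\Lambda$ centred at $o$. Write $x\rightsquigarrow o$ if there is a point $z$ such that $\beta(z)$ meets $B(x,1)$ and $z$ is joined to $o$ by a black curve in $\Lambda$. Put
\[g(x)=\Pb_p(x\rightsquigarrow o),\qquad A_\Lambda=\sup_xg(x)e^{\dist(o,x)/4}.\]
By \eqref{e:hole}, $A_\Lambda<\infty$. We bound it uniformly in $\Lambda$.

Let $\mathcal E_\rho$ be the event that $S_\rho$ contains a black nucleus outside $B(x,\rho)$. Suppose that $x\rightsquigarrow o$ and $\beta(o)\cap S_\rho=\emptyset$. Then $\mathcal E_\rho$ holds, since otherwise $S_\rho$ would contain every cell of the cluster carrying the curve, and so would contain $o$. Let $z'$ be the last point of the curve for which $\beta(z')$ meets $S_\rho$.

Let $\omega''$ be obtained from $\omega$ by resampling inside $S_\rho$. Every point of the curve after $z'$ has the same ball $\beta$ in $\omega''$ and is still black. By continuity, the same holds for $z'$. So in $\omega''$ we have $y\rightsquigarrow o$ for all $y$ in a unit ball centred in $S_\rho$. By the strong Markov property of the Poisson process \cite{Zu}, $\omega''$ has law $\Pb_p$ and is independent of $(S_\rho,\mathcal E_\rho)$. Therefore
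\begin{equation}\label{e:SL}
g(x)\le\Pb_p(\beta(o)\cap S_\rho\ne\emptyset)+\int J(x,y)g(y)\,dy,\qquad J(x,y)=\frac{\Pb_p(\mathcal E_\rho,\ \dist(y,S_\rho)\le1)}{\vol B(o,1)} .
\end{equation}
The set $S_\rho$ is covered by empty balls meeting $B(x,\rho)$. So the first term is at most $C_\rho e^{-\dist(o,x)/4}$, by \eqref{e:hole}.

The kernel $J$ depends only on $\dist(x,y)$. If $\alpha$ is the angle at $x$ between $o$ and $y$, the law of cosines gives
\[e^{\dist(o,y)}\ge\tfrac12\sin^2(\alpha/2)\,e^{\dist(o,x)+\dist(x,y)} .\]
The function $\sin(\alpha/2)^{-1/2}$ is integrable on the unit sphere for every $d\ge2$. Averaging over directions in \eqref{e:SL} therefore yields
\[A_\Lambda\le C_\rho+C\,\E_p[I_\rho\one_{\mathcal E_\rho}]\,A_\Lambda ,\]
where $C$ does not depend on $\rho$, $p$ or $\Lambda$.

At $p_c$ the set $S_\infty$ is bounded, so $\mathcal E_\rho$ fails for all large $\rho$. By Lemma \ref{l:int} and dominated convergence, we can fix $\rho$ with $C\,\E_{p_c}[I_\rho\one_{\mathcal E_\rho}]<1/4$. For this $\rho$, the variable $I_\rho\one_{\mathcal E_\rho}$ depends on finitely many colours given the tessellation, and it has an integrable bound that does not involve the colours. Its expectation is thus continuous in $p$. So there is $p_1>p_c$ at which $A_\Lambda\le C_\rho+A_\Lambda/2$. Letting $\Lambda\uparrow\HH$ gives $\Pb_{p_1}(x\leftrightarrow o)\le2C_\rho e^{-\dist(o,x)/4}$. The same bound holds for $p\le p_1$ by monotonicity.

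Finally, let $p\in(p_c,p_1]$ and take $m$ points whose mutual distances tend to infinity. The events that they lie in unbounded components are asymptotically independent, because each can be approximated by an event depending on a bounded neighbourhood. The probability that two of the points are connected tends to zero. So the number of infinite clusters stochastically dominates a binomial variable with parameters $m$ and $\theta(p)>0$, for every $m$. It is therefore almost surely infinite.
\end{proof}

\appendix
\section{List of notation}

\begin{center}
\begin{tabular}{l|l}
$t_\xi,\ r_\xi,\ \gamma_\xi$ & axial coordinate, distance to the axis, and axis of $\xi$\\
$H_\xi,\ \Omega_\xi$ & half-space in front of $\xi$; region allowed in front of a cut\\
$\XX,\ \Gamma,\ \Phi$ & possible neck positions; lattice; fundamental tile\\
$D_\xi,\ E_\xi,\ G_\xi$ & neck cylinder; half-neck event; half-cut event\\
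$\Fl(x)$ & union of the empty balls through the nucleus $x$\\
$K,\ K_\xi$ & cluster of the added nucleus; part of a cluster beyond the cut $\xi$\\
$N,\ \Delta,\ k$ & numbers of nuclei, cuts and exits of a block\\
$\Pb^0,\ \Qb,\ \langle\cdot\rangle$ & law seen from a black nucleus; law seen from a cut; unrooted block measure
\end{tabular}
\end{center}

\end{document}
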